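\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
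\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The inverse problem of thermal DFT]{The inverse problem of thermal density functional theory for interacting fermions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $v$-representability problem for $N$ fermions in $\R^d$ at positive temperature, for any dimension, any spin, and a class of repulsive interactions that contains the Coulomb interaction in $\R^3$. A density $\rho$ is the density of a canonical Gibbs state with finite kinetic energy if and only if
\[
\sqrt\rho\in H^1(\R^d)\qquad\text{and}\qquad \rho\log\rho\in L^1(\R^d).
\]
The external potential is the Bohm potential $\Delta\sqrt\rho/\sqrt\rho$, understood as a quadratic form, plus a function in $L^1(\rho\,dx)$. It is unique up to a constant. No positivity or smoothness of $\rho$ is assumed. The existence proof also works for ground-state ensembles, without the second condition. It follows that the exchange-correlation potential exists as a function in $L^1(\rho\,dx)$ and that the Kohn-Sham scheme is exact. For trapped systems in three dimensions, this potential is locally square integrable at every positive temperature. At zero temperature this can fail: for an arbitrarily small smooth perturbation of the Coulomb interaction, we construct a three-electron ground state whose density vanishes at a point and has no Kohn-Sham potential in $L^{3/2}_\loc$.
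\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper determines which functions arise as equilibrium densities of interacting fermions in an external potential.

\subsection{Motivation}
Consider the Hamiltonian
\begin{equation}\label{eq:H}
H_N(v,w)=\sum_{i=1}^N\bigl(-\Delta_i+v(x_i)\bigr)+\sum_{i<j}w(x_i,x_j)\qquad\text{on }\ \bigwedge\nolimits^N L^2(\R^d;\C^q).
\end{equation}
Density functional theory (DFT) describes its ground states \cite{HK64} and Gibbs states \cite{Mer65} through their one-particle density. The method of Kohn and Sham \cite{KS65} replaces \eqref{eq:H} by a non-interacting system with the same density. As explained in \cite{Cor25}, the exactness of this method depends on three questions.
\begin{enumerate}[label=(\arabic*)]
\item (Existence) Which densities come from a potential, and does the answer depend on $w$?
\item (Uniqueness) Does the density determine the potential?
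\item (Regularity) Does the exchange-correlation functional have a derivative, and what kind of object is it?
\end{enumerate}

The first question is the $v$-representability problem. Chayes, Chayes and Lieb \cite{CCL84} solved it for classical particles at positive temperature, and Chayes, Chayes and Ruskai \cite{CCR85} treated quantum lattice systems. For interacting fermions in the continuum, the general results we know of are one-dimensional. Sutter et al.\ showed that strictly positive $H^1$ densities on a circle are represented by distributional potentials, both at zero \cite{SPR24} and at positive temperature \cite{SPR25}. Carvalho Corso \cite{Cor25} answered all three questions for ground states of spinless fermions on an interval. He left open the Dirichlet problem, unbounded domains, spin, and higher dimensions, where even the appropriate class of potentials was unclear. For formal arguments at positive temperature on the three-dimensional torus, see \cite{Esc10}.

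The closest result in higher dimensions is due to Duboscq and Pinaud \cite{DP22}, following \cite{MP10}. They minimize the one-body free energy on $\R^d$ at fixed density and identify the minimizer as a Gibbs state, under the same two conditions on $\rho$ as ours. This is essentially the existence part of Theorem~\ref{thm:thermal} for $N=1$, and they note that it extends to the Fermi-Dirac entropy. In their setting, a perturbed state is brought back to the prescribed density by multiplication with an explicit function. No such formula is available for a correlated many-body state.

There is also a negative result. The preprint \cite{OAI26} constructs a Coulomb molecule whose ground-state density has no Kohn-Sham potential in Lieb's class $L^{3/2}+L^\infty$, because of its behaviour at infinity. A general theorem therefore needs a larger class of potentials. It should also avoid assuming that the density is strictly positive. This property is expected for molecular ground states \cite{FHHS}, but we know of no proof, and we show below that it fails for interactions arbitrarily close to the Coulomb one.

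\subsection{Main contributions}
Our results are the following.
\begin{enumerate}[label=(\arabic*)]
\item We characterize the Gibbs densities of interacting fermions in every dimension. The resulting set depends neither on the interaction nor on the temperature. At zero temperature, every density of finite kinetic energy is an ensemble ground-state density.
\item We prove a Hohenberg-Kohn theorem for the class of potentials that occurs.
\item We show that the exchange-correlation functional is differentiable, that its derivative is a function, and that the Kohn-Sham scheme is exact. This includes all molecular ground states.
\item In three dimensions, we show that locally regular potentials have locally regular Kohn-Sham potentials at positive temperature, but not always at zero temperature.
\end{enumerate}

\section{Results}

We first fix the setting, then state the theorems and describe their proofs.

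\subsection{Notation}
Fix integers $d,N,q\ge1$. Let $\cH_N=\bigwedge^NL^2(\R^d;\C^q)$ and $\cQ_N=\cH_N\cap H^1$. Expressions such as $|\Psi|^2$ include the sum over spins. A \emph{state} is an operator $\Gamma=\sum_kp_k|\Psi_k\rangle\langle\Psi_k|$ with orthonormal $\Psi_k\in\cH_N$, $p_k>0$ and $\sum_kp_k=1$. Its density, kinetic energy and entropy are
\[
\rho_\Gamma=\sum_kp_k\rho_{\Psi_k},\qquad T(\Gamma)=\sum_kp_k\norm{\nabla\Psi_k}^2,\qquad S(\Gamma)=-\sum_kp_k\log p_k,
\]
where $\rho_\Psi(x)=N\int|\Psi(x,Y)|^2\,dY$ and $Y=(x_2,\dots,x_N)$. By \cite{Lie83}, the densities of states with finite kinetic energy form the set
\[
\cR_N=\Bigl\{\rho\ge0:\ \sqrt\rho\in H^1(\R^d),\ \int\rho=N\Bigr\}.
\]
The temperature is denoted by $\theta\ge0$. For $\theta>0$, the \emph{equilibrium state} of an operator $H$ is $e^{-H/\theta}/\Tr e^{-H/\theta}$, provided that the trace is finite. For $\theta=0$, an equilibrium state is any state supported in the ground eigenspace, and all terms with a prefactor $\theta$ are omitted.

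The class $\cW$ of interactions consists of the symmetric measurable $w\ge0$ such that
\begin{equation}\label{eq:W}
\int w(x,y)|f(x)|^2\,dx\le C_w\norm f_{H^1}^2\qquad\text{for all $y\in\R^d$ and $f\in H^1(\R^d)$.}
\end{equation}
It contains $0$ and, for $d\ge2$, the function $|x-y|^{-1}$. We write $W=\sum_{i<j}w(x_i,x_j)$.

We call $v:\R^d\to(-\infty,+\infty]$ an \emph{ordinary potential} if it is measurable and $v_-$ is infinitesimally form bounded with respect to $-\Delta$. Then \eqref{eq:H} is defined by its closed form on $\{\Psi\in\cQ_N:\int v_+\rho_\Psi<\infty\}$. Lieb's class in $\R^3$, traps and hard walls are all of this kind.

To introduce the larger class, let $\rho\in\cR_N$ and put
\[
\phi=\sqrt\rho,\qquad\Omega=\{\rho>0\},\qquad Df=\nabla f-\frac{\nabla\phi}{\phi}f,
\]
with $\nabla\phi/\phi=0$ outside $\Omega$. Formally $D^*D=-\Delta+\Delta\phi/\phi$. This way of absorbing the Bohm potential $\Delta\phi/\phi$ into the kinetic energy goes back to \cite{AHS77} and is also used in \cite{DP22}. We work with the spaces
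\[
\cC=\{f\in H^1(\R^d):|f|\le C\phi\text{ for some }C\},\qquad
\cC_N=\{\Psi\in\cQ_N:\rho_\Psi\le C\rho\text{ for some }C\}.
\]
For real $\nu\in L^1(\rho)\coloneqq L^1(\rho\,dx)$, the forms
\[
\fh_\nu(f)=\norm{Df}^2+\int\nu|f|^2,\qquad
\fa_{\nu,w}(\Psi)=\sum_{i=1}^N\norm{D_i\Psi}^2+\int\nu\rho_\Psi+\inner{\Psi,W\Psi}
\]
are finite on $\cC$ and $\cC_N$, respectively.

\begin{definition}[Potentials and representability]\label{def:V}
The class $\cV_\rho$ consists of the expressions
\[
v=\frac{\Delta\sqrt\rho}{\sqrt\rho}+\nu
\]
with real $\nu\in L^1(\rho)$ such that $\fh_\nu$ is bounded below. For these, $\fa_{\nu,w}$ is bounded below and closable (Lemma~\ref{lem:closable}), and $H_N(v,w)$ denotes the self-adjoint operator on $\bigwedge^NL^2(\Omega;\C^q)$ associated with its closure. We say that $v$ \emph{represents} $\rho$ for $(w,\theta)$ if $H_N(v,w)$ has an equilibrium state with density $\rho$ and finite kinetic energy.
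\end{definition}

\subsection{Main results (1) -- Characterization of $v$-representability}

\begin{theorem}[Characterization of Gibbs densities]\label{thm:thermal}
Let $w\in\cW$ and $\theta>0$. A density $\rho\in\cR_N$ is represented for $(w,\theta)$ by some $v\in\cV_\rho$ if and only if it belongs to
\[
\cD_N=\{\rho\in\cR_N:\ \rho\log\rho\in L^1(\R^d)\}.
\]
In particular, the set of Gibbs densities is independent of $w$ and $\theta$.
\end{theorem}

\begin{theorem}[Ground-state densities]\label{thm:zero}
Let $w\in\cW$. Every $\rho\in\cR_N$ is represented for $(w,0)$ by some $v\in\cV_\rho$ with $\nu$ bounded above. If $d=1$ and $q\le2$, the ground state can be chosen pure.
\end{theorem}

The last statement covers the real line, intervals with Dirichlet conditions, and electrons with spin. From now on we call $\rho$ \emph{admissible} if $\rho\in\cD_N$ when $\theta>0$, and if $\rho\in\cR_N$ when $\theta=0$. The next result shows that Definition~\ref{def:V} contains the usual notion of representability.

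\begin{proposition}[Consistency with ordinary potentials]\label{prop:ordinary}
Let $w\in\cW$, $\theta\ge0$, and let $v$ be an ordinary potential. Suppose that $H_N(v,w)$ has an equilibrium state with finite energy and density $\rho$. Then $\rho$ is admissible, and it is represented for $(w,\theta)$ by an element $\Delta\phi/\phi+\nu$ of $\cV_\rho$ which equals $v$, in the sense that
\begin{equation}\label{eq:ordinary}
\fh_\nu(f)=\int|\nabla f|^2+v|f|^2\qquad\text{for all }f\in\cC.
\end{equation}
\end{proposition}

\subsection{Main results (2) -- The Hohenberg-Kohn theorem}
We call $\rho$ \emph{irreducible} if $1_A\sqrt\rho\in H^1(\R^d)$ implies $\int_A\rho\in\{0,N\}$. This holds, for example, when $\rho$ is continuous and $\{\rho>0\}$ is connected.

\begin{theorem}[Uniqueness of the potential]\label{thm:HK}
Suppose that $v,v'\in\cV_\rho$ both represent $\rho$ for $(w,\theta)$. If $\theta=0$, suppose also that $\rho$ is irreducible. Then $\nu-\nu'$ is constant almost everywhere on $\Omega$.
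\end{theorem}

\begin{remark}[Irreducibility cannot be omitted]
Take $d=q=1$, $N=2$, $w=0$ and $\rho(x)=2\sin^2(\pi x)1_{(0,2)}(x)$. Then $\nu=c1_{(0,1)}$ represents $\rho$ at $\theta=0$ for all small $c$.
\end{remark}

\subsection{Main results (3) -- The Kohn-Sham scheme}
For admissible $\rho$, the universal functional is
\begin{equation}\label{eq:F}
F_w(\rho)=\inf\{\cF(\Gamma):\rho_\Gamma=\rho,\ T(\Gamma)<\infty\},\qquad \cF(\Gamma)=T(\Gamma)+\Tr W\Gamma-\theta S(\Gamma).
\end{equation}
The Hartree potential $v_H(x)=\int w(x,y)\rho(y)\,dy$ is bounded by \eqref{eq:W}. The exchange-correlation functional is
\[
E_\xc(\rho)=F_w(\rho)-F_0(\rho)-\frac12\iint w(x,y)\rho(x)\rho(y)\,dx\,dy .
\]
We differentiate along relative variations of the density, taken from
\[
\cA=\{g\in L^\infty(\Omega;\R):\phi g\in H^1(\R^d)\},\qquad \cA_0=\Bigl\{g\in\cA:\int g\rho=0\Bigr\}.
\]

\begin{theorem}[The exchange-correlation potential]\label{thm:xc}
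Let $w\in\cW$ and $\theta\ge0$. Let $\rho$ be admissible, and irreducible if $\theta=0$. There is a function $v_\xc\in L^1(\rho)$, unique up to a constant, such that
\[
\frac{d}{dt}\Big|_{t=0}E_\xc\bigl(\rho(1+tg)\bigr)=\int v_\xc\,\rho g\qquad\text{for all }g\in\cA_0 .
\]
\end{theorem}

\begin{theorem}[Exactness of the Kohn-Sham scheme]\label{thm:KS}
Let $w,\theta,v,\rho$ be as in Proposition~\ref{prop:ordinary}, with $\rho$ irreducible if $\theta=0$. Then the form of
\[
h=-\Delta+v+v_H+v_\xc
\]
is bounded below and closable on $\cC$, and $\sum_{i=1}^Nh_i$ has an equilibrium state with density $\rho$ at the same temperature. For $\theta=0$, its one-body density matrix obeys the Aufbau principle
\begin{equation}\label{eq:aufbau}
1_{(-\infty,\mu)}(h)\le\gamma\le1_{(-\infty,\mu]}(h)\qquad\text{for some }\mu\in\R .
\end{equation}
Irreducibility is automatic for molecules, that is, when $d=3$, $w=|x-y|^{-1}$ and $v=-\sum_{m=1}^MZ_m|x-R_m|^{-1}$.
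\end{theorem}

The Bohm potential has dropped out of this statement: the Kohn-Sham potential differs from $v$ by a function. In particular, the molecule of \cite{OAI26} has a Kohn-Sham potential, although not one in $L^{3/2}+L^\infty$.

\subsection{Main results (4) -- Local regularity of the Kohn-Sham potential}
At positive temperature, one stays within a standard local class.

\begin{theorem}[Regularity at positive temperature]\label{thm:regular}
Let $d=3$ and $\theta>0$. Assume that $w,w^2\in\cW$, as is the case for the Coulomb interaction. Let $v\in L^2_\loc$ satisfy $v_-\in L^2+L^\infty$ and $v(x)\ge|x|^\epsilon$ for some $\epsilon>0$ and all large $|x|$. Then the Gibbs density $\rho$ lies in $H^2_\loc$ and is positive at every point. Moreover $v_\xc\in L^2_\loc(\R^3)$, and $h$ is the Friedrichs extension of $-\Delta+v+v_H+v_\xc$ from $C_c^\infty(\R^3)$.
\end{theorem}

The ground-state densities in the Neumann setting of \cite{Cor25} are also strictly positive, whatever the interaction. This does not carry over to three dimensions.

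\begin{theorem}[Failure of regularity at zero temperature]\label{thm:counter}
Let $d=3$, $q=2$, $N=3$ and $\theta=0$. There are radial $v,\eta\in C_c^\infty(\R^3)$, arbitrarily small in any given $C^k$ norm, such that $w(x,y)=|x-y|^{-1}+\eta(x-y)$ belongs to $\cW$ and the following holds.
\begin{enumerate}[label=(\roman*)]
\item $H_3(v,w)$ has ground states, and every ground-state density $\rho$ satisfies $\rho(0)=0$.
\item Let $v_s\in L^{3/2}_\loc(\R^3)$, and let $h=-\Delta+v_s$ be semibounded with form core $C_c^\infty(\R^3)$. Then no such $\rho$ is the density of a ground-state ensemble of $h_1+h_2+h_3$.
\end{enumerate}
\end{theorem}

Unlike the obstruction in \cite{OAI26}, this one is local, so no change in the conditions at infinity removes it. On the other hand, our interaction is not exactly Coulomb.

\subsection{Key steps of the proofs}
We begin with convex duality, as in \cite{Lie83,SPR24}, but in the space $\cA$ of relative variations. There every admissible density is an interior point, so a Lagrange multiplier $\lambda\in\cA^*$ exists. Such a functional need not be a function, a measure, or even a distribution. The main task is to show that it is a function.

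Multiplying the minimizing state by $1+t\sum_ig(x_i)$ expresses $\lambda(g)+\lambda(Kg)$ as an integral of $g$. Here $K$ is the positive operator whose kernel is the conditional pair density. This test function, and a version of $K$, are used in \cite[Section 5]{Cor25} to prove uniqueness in one dimension. We do not invert $1+K$, and use only the positivity of $K$. First we show that the one-body form defined by $\lambda$ is bounded below. Evaluating it at $\sqrt{\rho Kg}$ bounds $\lambda(Kg)$ from below without any derivative of $g$, and hence bounds $\lambda(g)$ from above. This upper bound, applied to $Kg$, then bounds $\lambda(g)$ from below.

The potential so obtained need not be a small perturbation of the kinetic energy. We therefore construct the operator by a closability argument that needs no relative bound.

For Theorem~\ref{thm:regular}, the density is positive because a Gibbs state occupies a complete set of eigenfunctions. In Theorem~\ref{thm:counter}, we arrange for the ground state to change sign under every reflection, which forces it to vanish when an electron is at the origin.

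\subsection{Outline of the paper}
Section~\ref{sec:background} constructs the operators and the multiplier. Section~\ref{sec:vrep} proves Theorems~\ref{thm:thermal} and~\ref{thm:zero} and Proposition~\ref{prop:ordinary}. Theorem~\ref{thm:HK} is proved in Section~\ref{sec:HK}, Theorems~\ref{thm:xc} and~\ref{thm:KS} in Section~\ref{sec:xc}, and Theorems~\ref{thm:regular} and~\ref{thm:counter} in Section~\ref{sec:reg}. Section~\ref{sec:conclusion} lists open questions.

\section{Mathematical background on weighted spaces and quadratic forms}\label{sec:background}

Throughout this section, $\rho\in\cR_N$ and $w\in\cW$ are fixed.

\subsection{Calculus relative to a density}
For $g\in\cA$, define $\nabla g=D(\phi g)/\phi$ on $\Omega$, and put
\[
\norm g_\cA=\norm g_\infty+\norm{\phi\nabla g},\qquad B(g)=-\int\nabla\phi\cdot\nabla(\phi g).
\]
This norm is equivalent to $\norm g_\infty+\norm{\phi g}_{H^1}$. Thus $\cA$ is a Banach space and $B\in\cA^*$. Formally, $B(g)$ is the integral of $\Delta\phi/\phi$ against $\rho g$.

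\begin{lemma}[Product and chain rules]\label{lem:calculus}
The space $\cA$ contains the bounded Lipschitz functions. It is stable under products, positive parts and composition with $C^1$ functions, and the usual rules for $\nabla$ apply. Moreover, let $\cK$ be a separable Hilbert space, let $U\in H^1(\R^d;\cK)$ satisfy $|U|\le C\phi$, and let $g\in\cA$. Then $gU\in H^1$, $|U|\in\cC$, $|U|^2/\rho\in\cA$, and
\begin{gather}
D(gU)=g\,DU+U\,\nabla g,\qquad |U|\,D|U|=\operatorname{Re}\inner{U,DU},\qquad \bigl|D|U|\bigr|\le|DU|,\label{eq:rules}\\
\norm{DU}^2=\norm{\nabla U}^2+B(|U|^2/\rho).\label{eq:bohm}
\end{gather}
\end{lemma}

\begin{proof}
On almost every line parallel to a coordinate axis, $\phi$ is an $H^1$ function of one variable, so $\{\phi>0\}$ is a union of open intervals. Suppose that $|f|\le C\phi$ on such a line, and that $f$ is locally absolutely continuous on these intervals with $f'$ square integrable on their union. Then $f$ belongs to $H^1_0$ of each interval, hence to $H^1$ of the line, and $f'=0$ almost everywhere on $\{\phi=0\}$. The assertions about $\cA$ and $gU$ thus reduce to the one-variable rules on intervals where $\phi>0$.

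The remaining rules in \eqref{eq:rules} follow from $|U|\nabla|U|=\operatorname{Re}\inner{U,\nabla U}$. Since $|U|/\phi\in\cA$, also $r=|U|^2/\rho\in\cA$. Expanding the square gives
\[
|DU|^2-|\nabla U|^2=-\frac{\nabla\phi}\phi\cdot\nabla(\phi^2r)+r|\nabla\phi|^2=-\nabla\phi\cdot\nabla(\phi r),
\]
which is \eqref{eq:bohm}.
\end{proof}

Let $\cM$ be the set of states with $T(\Gamma)<\infty$ and $\rho_\Gamma\le C\rho$ for some $C$. The eigenvectors $\Psi_k$ of such a state lie in $\cC_N$. We associate with $\Gamma\in\cM$ the Hilbert space valued function
\begin{equation}\label{eq:U}
U(x)=\bigl(\sqrt{Np_k}\,\Psi_k(x,\cdot)\bigr)_k .
\end{equation}
It satisfies $|U|^2=\rho_\Gamma$ and $\norm{\nabla U}^2=T(\Gamma)$. In particular $\rho_\Gamma/\rho\in\cA$.

\subsection{Construction of the Hamiltonian}

\begin{lemma}[Semiboundedness implies closability]\label{lem:closable}
Let $\nu\in L^1(\rho)$ be real, with $\fh_\nu$ bounded below. Then $\fh_\nu$ and $\fa_{\nu,w}$ are densely defined, bounded below and closable. If $h$ is the operator associated with the closure of $\fh_\nu$, then $H_N(v,0)=\sum_ih_i$.
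\end{lemma}

\begin{proof}
The space $\phi C_c^\infty\subset\cC$ is dense in $L^2(\Omega)$, and $\cC_N$ contains all Slater determinants with orbitals in $\cC^q$. So the forms are densely defined. After adding a constant to $\nu$, we may assume that $\fh\coloneqq\fh_\nu\ge\norm\cdot^2$. It suffices to consider real functions. We use two properties of $\fh$.
\begin{enumerate}[label=(\alph*)]
\item $\fh(f)=\fh(f_+)+\fh(f_-)$ for $f\in\cC$.
\item If $f_m,f\in\cC$, $f_m\to f$ in $L^2$, and $|f_m|\le C\phi$ with $C$ independent of $m$, then $\fh(f)\le\liminf\fh(f_m)$.
\end{enumerate}
The first is the chain rule. For the second, dominated convergence gives $\int\nu f_m^2\to\int\nu f^2$ and $f_m\nabla\phi/\phi\to f\nabla\phi/\phi$ in $L^2$. Hence $Df_m\to Df$ as distributions, and $\norm{Df}\le\liminf\norm{Df_m}$.

Let $X$ be the completion of $\cC$ in the norm $\fh^{1/2}$. We claim that a sequence $0\le f_n\in\cC$ which is bounded in $X$ and tends to $0$ in $L^2$ tends to $0$ weakly in $X$. Let $\xi$ be the weak limit of a subsequence. By Mazur's lemma, there are convex combinations $k_n\ge0$ of the $f_m$ with $m\ge n$ such that $k_n\to\xi$ in $X$. They also tend to $0$ in $L^2$. For fixed $n$, the functions $(k_n-k_m)_+$ are bounded by $k_n$ and converge to $k_n$ in $L^2$ as $m\to\infty$. By (b) and (a),
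\[
\fh(k_n)\le\liminf_m\fh\bigl((k_n-k_m)_+\bigr)\le\lim_m\fh(k_n-k_m)=\norm{k_n-\xi}_X^2 .
\]
Letting $n\to\infty$ gives $\xi=0$, which proves the claim.

Now let $f_n$ be Cauchy in $X$ and tend to $0$ in $L^2$. By (a), the claim applies to $(f_n)_+$ and $(f_n)_-$. The limit of $f_n$ in $X$ is therefore $0$, and $\fh$ is closable.

Finally, expand $\Psi\in\cC_N$ as $\sum_jf_j(x_1)\Xi_j$, where $(\Xi_j)$ is an orthonormal basis in all the other variables. Then $f_j\in\cC$ and $\fa_{\nu,0}(\Psi)=N\sum_j\fh(f_j)$. So $\fa_{\nu,0}$ is a restriction of the closed form of $\sum_ih_i$. Its domain contains the span of the determinants above, which is a form core. Adding the nonnegative closable form of $W$ preserves closability.
\end{proof}

\subsection{Constrained search and multipliers}
We recall three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item \cite[Theorem 1.2]{Lie83} Every $\rho'\in\cR_N$ is the density of a Slater determinant with kinetic energy at most $C_N\norm{\sqrt{\rho'}}_{H^1}^2$. The construction works in any dimension.
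\item \cite[Chapter I, \S2 and \S5]{ET99} Let a convex function from a Banach space to $(-\infty,+\infty]$ be bounded above near a point. Then it is continuous and has a subgradient there. If the subgradient is unique, it is the Gateaux derivative.
\item \cite{OP93} Let $L$ be semibounded with $Z=\Tr e^{-L}<\infty$, and let $\Tr L\Gamma<\infty$. Then $S(\Gamma)$ is finite, and
\[
S(\Gamma)=\Tr L\Gamma+\log Z-S(\Gamma\,|\,e^{-L}/Z).
\]
The relative entropy $S(\cdot\,|\,\cdot)$ is nonnegative, vanishes only for equal states, and is lower semicontinuous in trace norm.
\end{enumerate}

For admissible $\rho$, $\lambda\in\cA^*$ and $\Gamma\in\cM$, put
\begin{equation}\label{eq:Flambda}
\cF_\lambda(\Gamma)=\cF(\Gamma)+(B+\lambda)(\rho_\Gamma/\rho)=\norm{DU}^2+\lambda(\rho_\Gamma/\rho)+\Tr W\Gamma-\theta S(\Gamma).
\end{equation}
The second equality is \eqref{eq:bohm}. We call $\lambda$ a \emph{multiplier} if
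\begin{equation}\label{eq:multiplier}
\cF_\lambda(\Gamma')\ge E\coloneqq F_w(\rho)+(B+\lambda)(1)\qquad\text{for all }\Gamma'\in\cM .
\end{equation}
Equality then holds for every minimizer in \eqref{eq:F}.

\begin{lemma}[Existence of a minimizer and a multiplier]\label{lem:dual}
Let $\rho$ be admissible. Then $\cF$ is finite on $\cM$, the infimum in \eqref{eq:F} is attained, and a multiplier exists. If all multipliers agree on $\cA_0$, then
\begin{equation}\label{eq:derivative}
\frac d{dt}\Big|_{t=0}F_w\bigl(\rho(1+tg)\bigr)=-(B+\lambda)(g)\qquad\text{for all }g\in\cA_0 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\theta>0$, and let $V=-\log\min\{1,\rho+e^{-|x|}\}$. Then $0\le V\le|x|$, $\int e^{-V}<\infty$ and $\int V\rho\le\int\rho|\log\rho|$. By the Golden-Thompson inequality, $L=\sum_i(-\Delta_i/(2\theta)+V(x_i))$ has $Z=\Tr e^{-L}<\infty$. By (F3), every $\Gamma\in\cM$ has finite entropy, and
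\[
\cF(\Gamma)=\tfrac12T(\Gamma)+\Tr W\Gamma+\theta S(\Gamma\,|\,e^{-L}/Z)-\theta\int V\rho_\Gamma-\theta\log Z .
\]
Thus, on the states in $\cM$ with a given density, $\cF$ is lower semicontinuous in trace norm and bounded below by $T/2-C$. This is also true for $\theta=0$.

Choose a locally bounded $V_*\ge0$ tending to infinity with $\int V_*\rho<\infty$. Along a minimizing sequence for \eqref{eq:F}, the expectation of $\sum_i(-\Delta_i+V_*(x_i))$ is bounded. This operator has compact resolvent, so a subsequence converges in trace norm. The limit has density $\rho$ and is a minimizer.

For $g\in\cA_0$, let $J(g)=F_w(\rho(1+g))$ if $\rho(1+g)\in\cR_N$, and $J(g)=+\infty$ otherwise. By the lower bound above, $J$ never equals $-\infty$. It is convex because $S$ is concave. For $\norm g_\cA\le1/2$, the functions $\phi\sqrt{1+g}$ are bounded in $H^1$, so $J$ is bounded above there by (F1) and \eqref{eq:W}. By (F2), $J$ has a subgradient at $0$. Every $\Gamma'\in\cM$ has density $\rho(1+g)$ with $g\in\cA_0$. Hence $\lambda$ is a multiplier exactly when $-(B+\lambda)|_{\cA_0}\in\partial J(0)$. Since $\cA=\cA_0\oplus\R$, a multiplier exists, and \eqref{eq:derivative} follows from (F2).
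\end{proof}

\section{Characterization of $v$-representable densities}\label{sec:vrep}

\subsection{Multipliers are functions}
In this subsection, $\rho$ is admissible, $\lambda$ is any multiplier, and $\Gamma=\sum_kp_k|\Psi_k\rangle\langle\Psi_k|$ is any minimizer in \eqref{eq:F}. Let $U$ be given by \eqref{eq:U}, so that $|U|=\phi$. For $\theta>0$, define the entropy density
\[
s=\sum_kp_k|\log p_k|\,\rho_{\Psi_k},\qquad\text{so that}\quad\int s=NS(\Gamma)<\infty .
\]
The central result of the paper is the following.

\begin{proposition}[Integrability of the multiplier]\label{prop:main}
There is a real $\nu\in L^1(\rho)$ such that $\lambda(g)=\int\nu\rho g$ for all $g\in\cA$. The form $\fh_\nu$ is bounded below, and $\nu\le C+\theta s/\rho$.
\end{proposition}

We need two lemmas. The first passes from the $N$-body bound \eqref{eq:multiplier} to a one-body bound.

\begin{lemma}[One-body lower bound]\label{lem:onebody}
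The Hermitian form $\fh(f)=\norm{Df}^2+\lambda(|f|^2/\rho)$ is bounded below on $\cC^q$.
\end{lemma}

\begin{proof}
Fix orthonormal $e_1,\dots,e_N\in\cC^q$, and let $C_0$ be the maximum of $\fh$ on the unit sphere of their span. Given a normalized $f\in\cC^q$, choose $e_{N+1}\in\cC^q$ such that $e_1,\dots,e_{N+1}$ are orthonormal and their span contains $f$. Let $\mu_1\le\dots\le\mu_{N+1}$ be the eigenvalues of $\fh$ on this span. The min-max principle gives $\mu_1\le\fh(f)$ and $\mu_N\le C_0$.

Let $\Psi$ be the Slater determinant of the first $N$ eigenvectors. It is a normalized combination of the products $e_{\pi(1)}\otimes\dots\otimes e_{\pi(N)}$ with injective $\pi$, so $|\Psi|^2\le\sum_\pi\prod_i|e_{\pi(i)}(x_i)|^2$. Of any two distinct indices, at least one is at most $N$. Hence \eqref{eq:W} gives
\[
\inner{\Psi,W\Psi}\le C_N\sum_{i\ne j}\iint w(x,y)|e_i(x)|^2|e_j(y)|^2\,dx\,dy\le C_N'C_w\max_{i\le N}\norm{e_i}_{H^1}^2\eqqcolon C_1,
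\]
and $C_1$ does not depend on $f$. Applying \eqref{eq:multiplier} to the pure state $\Psi$, we obtain
\[
E\le\mu_1+\dots+\mu_N+C_1\le\fh(f)+(N-1)C_0+C_1.\qedhere
\]
\end{proof}

For $g\in\cA$, let $G=\sum_{i=1}^Ng(x_i)$ and $G'=\sum_{i=2}^Ng(x_i)$. We view $G'$ as a bounded operator on the space in which $U$ takes its values. It does not depend on $x$, so it commutes with $D$. Define
\[
(Kg)(x)=\frac{\inner{U(x),G'U(x)}}{\rho(x)},\qquad x\in\Omega .
\]
If $g\ge0$, then $\rho Kg=|G'^{1/2}U|^2$, so $0\le Kg\in\cA$ by Lemma~\ref{lem:calculus}. Let also
\[
\omega(x)=N\sum_kp_k\int(W|\Psi_k|^2)(x,Y)\,dY .
\]
This function is nonnegative and integrable.

\begin{lemma}[Euler-Lagrange identity]\label{lem:EL}
For $0\le g\in\cA$,
\begin{equation}\label{eq:EL}
\lambda(g)+\lambda(Kg)+\norm{G'^{1/2}DU}^2=\int g\,\bigl(E\rho+\theta s-|DU|^2-\omega\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $m=\int g\rho=\Tr G\Gamma$. For small $t\in\R$, consider
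\[
\Gamma_t=Z_t^{-1}(1+tG)\Gamma(1+tG),\qquad Z_t=\Tr(1+tG)^2\Gamma=1+2tm+O(t^2).
\]
Its density and kinetic energy are $|U_t|^2$ and $\norm{\nabla U_t}^2$, where $U_t=Z_t^{-1/2}(1+tg+tG')U$. By Lemma~\ref{lem:calculus}, $\Gamma_t\in\cM$. We expand the four terms in \eqref{eq:Flambda}.

Since $|U|=\phi$ and $D\phi=0$, we have $\operatorname{Re}\inner{U,DU}=0$. The term containing $\nabla g$ therefore vanishes at first order, and
\begin{align*}
\norm{DU_t}^2&=(1-2tm)\norm{DU}^2+2t\Bigl(\int g|DU|^2+\norm{G'^{1/2}DU}^2\Bigr)+O(t^2),\\
\lambda(\rho_{\Gamma_t}/\rho)&=(1-2tm)\lambda(1)+2t\lambda(g+Kg)+O(t^2),\\
\Tr W\Gamma_t&=(1-2tm)\Tr W\Gamma+2t\int g\omega+O(t^2).
\end{align*}
In the second line we used that $Z_t\rho_{\Gamma_t}/\rho$ is a polynomial in $t$ with coefficients in $\cA$.

Now let $\theta>0$. The state $\Gamma_t$ has the same nonzero eigenvalues as
\[
\Gamma'=\Gamma^{1/2}(1+A_t)\Gamma^{1/2},\qquad A_t=Z_t^{-1}(1+tG)^2-1=2t(G-m)+O(t^2).
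\]
Write $\Gamma'=\sum_lp'_l|\Phi_l\rangle\langle\Phi_l|$. The $\Phi_l$ lie in the closed span of the $\Psi_k$. Using $\log a\le a-1$ and $\Tr A_t\Gamma=0$, we find
\begin{align*}
0\le S(\Gamma'|\Gamma)&=\sum_{k,l}|\inner{\Psi_k,\Phi_l}|^2\,p_l'\log\frac{p'_l}{p_k}\le\sum_k\frac{\norm{\Gamma'\Psi_k}^2}{p_k}-1\\
&\le\Tr(1+A_t)\Gamma(1+A_t)-1=\Tr A_t^2\Gamma=O(t^2).
\end{align*}
Consequently,
\[
S(\Gamma_t)=\sum_kp_k|\log p_k|\bigl(1+\inner{\Psi_k,A_t\Psi_k}\bigr)-S(\Gamma'|\Gamma)=(1-2tm)S(\Gamma)+2t\int gs+O(t^2).
\]
The terms with the factor $1-2tm$ add up to $(1-2tm)E$. Since $\cF_\lambda(\Gamma_t)\ge E$ for both signs of $t$, the coefficient of $t$ vanishes. This is \eqref{eq:EL}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $0\le g\in\cA$ and $f=|G'^{1/2}U|\in\cC$. Then
\[
f^2=\rho Kg,\qquad \norm f^2=(N-1)\int g\rho,\qquad |Df|\le|G'^{1/2}DU| .
\]
Lemma~\ref{lem:onebody} gives
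\[
\lambda(Kg)+\norm{G'^{1/2}DU}^2\ge\fh(f)\ge-C\int g\rho .
\]
Inserting this in \eqref{eq:EL} and enlarging $C$, we obtain the upper bound
\begin{equation}\label{eq:upper}
\lambda(g)\le\int g\tau\qquad\text{for all }0\le g\in\cA,\qquad\text{where }\tau=C\rho+\theta s .
\end{equation}

Since $0\le Kg\in\cA$, we may apply \eqref{eq:upper} to $Kg$. By Fubini's theorem,
\[
\lambda(Kg)+\norm{G'^{1/2}DU}^2\le\int\tau\,Kg+\norm{G'^{1/2}DU}^2=\int g\tau',
\]
where $\tau'=0$ if $N=1$, and otherwise
\[
\tau'(x_2)=N(N-1)\sum_kp_k\int\Bigl(\frac{\tau(x_1)}{\rho(x_1)}|\Psi_k|^2+|D_1\Psi_k|^2\Bigr)\,dx_1\,dx_3\cdots dx_N .
\]
This function is integrable, with $\int\tau'=(N-1)(\int\tau+\norm{DU}^2)$. A second use of \eqref{eq:EL} now gives the lower bound
\[
\lambda(g)\ge\int g\,\bigl(E\rho-|DU|^2-\omega-\tau'\bigr).
\]

Splitting a general $g\in\cA$ into $g_+-g_-$, we conclude that $|\lambda(g)|\le\int_\Omega|g|\tau_*$ for an integrable $\tau_*\ge0$. So $\lambda$ extends to a bounded functional on $L^1(\Omega,\tau_*\,dx)$. Hence $\lambda(g)=\int\nu\rho g$ for a function $\nu$ with $|\nu|\rho\le\tau_*$. The lower bound on $\fh_\nu$ is Lemma~\ref{lem:onebody}, and $\nu\le\tau/\rho$ follows from \eqref{eq:upper} with $g\in C_c^\infty$.
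\end{proof}

\subsection{Sufficient conditions}

\begin{lemma}[Multipliers represent the density]\label{lem:represent}
Let $\rho$ be admissible, let $\lambda$ be a multiplier, and let $v=\Delta\phi/\phi+\nu$ with $\nu$ from Proposition~\ref{prop:main}. Then every minimizer $\Gamma$ in \eqref{eq:F} is an equilibrium state of $H=H_N(v,w)$.
\end{lemma}

\begin{proof}
For $\Gamma'\in\cM$, we have $\cF_\lambda(\Gamma')=\Tr H\Gamma'-\theta S(\Gamma')$. If $\theta=0$, then \eqref{eq:multiplier} gives $H\ge E$ on the form core $\cC_N$. Since $\Tr H\Gamma=E$, the state $\Gamma$ is supported in the ground eigenspace.

Let $\theta>0$, and let $\Phi_1,\dots,\Phi_n\in\cC_N$ be orthonormal. Apply \eqref{eq:multiplier} to their mixture with weights proportional to $e^{-\fa_{\nu,w}(\Phi_j)/\theta}$. This gives
\[
\sum_{j=1}^ne^{-\fa_{\nu,w}(\Phi_j)/\theta}\le e^{-E/\theta}.
\]
By approximation and Gram-Schmidt orthonormalization, the same holds for orthonormal families in the form domain of $H$. The min-max principle then shows that $H$ has discrete spectrum and $Z=\Tr e^{-H/\theta}\le e^{-E/\theta}$. Thus
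\[
\Tr H\Gamma-\theta S(\Gamma)=E\le-\theta\log Z,
\]
and $\Gamma$ is the Gibbs state by (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
The first statement follows from Lemma~\ref{lem:dual}, Proposition~\ref{prop:main} and Lemma~\ref{lem:represent}. For the second, it suffices to find a pure minimizer in \eqref{eq:F}. We use the reduction of Lieb and Mattis \cite{LM62}. Let $a=N$ if $q=1$, and $a=\lceil N/2\rceil$ if $q=2$.

For $q=2$, split the vectors $\sqrt{p_k}\Psi_k$ of a minimizer according to the number of up spins. Each of these sectors maps into the sector with $a$ up spins by an isometry that acts only on spins and commutes with permutations. Indeed, flip all spins if there are fewer than $a$ up spins, and then apply the polar part of a power of the spin lowering operator. These operations preserve the total density and energy.

A wave function with $a$ up spins is determined by one spatial component, antisymmetric in $x_1,\dots,x_a$ and in $x_{a+1},\dots,x_N$. Its restriction to
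\[
\Sigma=\{x_1<\dots<x_a,\ x_{a+1}<\dots<x_N\}
\]
is an arbitrary element of $H^1_0(\Sigma)$. For $q=1,2$, let $\psi_l$ be the restrictions obtained from the minimizer. Then $(\sum_l|\psi_l|^2)^{1/2}\in H_0^1(\Sigma)$ defines a pure state with the same density and interaction energy, and with no larger kinetic energy.
\end{proof}

\subsection{Necessary conditions}

\begin{lemma}[The entropy condition]\label{lem:entropy}
Let $\rho\in\cR_N$. If every state in $\cM$ has finite entropy, then $\rho\in\cD_N$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty((-1,2)^d;[0,1])$ with $\chi=1$ on $[0,1]^d$. For $z\in\Z^d$, let $f_z=\phi\chi(\cdot-z)$, with a fixed spin, and $m_z=\norm{f_z}^2$. Then $\sum_z\norm{f_z}^2_{H^1}<\infty$.

Suppose that $\sum_zm_z|\log m_z|=\infty$. The sum then diverges over some class modulo $3\Z^d$, and within this class the $f_z$ have disjoint supports. Let $\Phi$ be the normalized determinant of $N-1$ nonzero members. Summing over the other members, we obtain a state
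\[
c\sum_z|f_z\wedge\Phi\rangle\langle f_z\wedge\Phi|\in\cM
\]
with eigenvalues $cm_z$. Its entropy is infinite, which is a contradiction. So $\sum_zm_z|\log m_z|<\infty$.

On $z+[0,1]^d$, we have $\rho\log(1/\rho)\le\rho|\log m_z|+m_z$. Hence the negative part of $\rho\log\rho$ is integrable. The positive part is integrable by the Sobolev inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thermal}]
Sufficiency follows from Lemmas~\ref{lem:dual} and~\ref{lem:represent}. Conversely, suppose that $v$ represents $\rho$. Every state in $\cM$ has finite energy for $H_N(v,w)$, and hence finite entropy by (F3). So $\rho\in\cD_N$ by Lemma~\ref{lem:entropy}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ordinary}]
Finiteness of the energy gives $\rho\in\cR_N$ and $v\in L^1(\rho)$. So every state in $\cM$ has finite energy, and $\rho$ is admissible as in the previous proof. The equilibrium state minimizes $\cF(\Gamma')+\int v\rho_{\Gamma'}$ over $\cM$. This says that $\lambda(g)=\int v\rho g-B(g)$ is a multiplier. Proposition~\ref{prop:main} and Lemma~\ref{lem:represent} provide $\nu$, and \eqref{eq:ordinary} follows from \eqref{eq:bohm}.
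\end{proof}

\section{The Hohenberg-Kohn theorem}\label{sec:HK}

The proof starts with the classical argument of \cite{HK64,Mer65}. At zero temperature, a condition on the density then replaces unique continuation. A related argument for everywhere positive densities appears in \cite{CDG26}; see also \cite{Cor26} for non-interacting systems.

\begin{proof}[Proof of Theorem~\ref{thm:HK}]
The density is admissible by Theorem~\ref{thm:thermal}. By the variational principle, both $g\mapsto\int\nu\rho g$ and $g\mapsto\int\nu'\rho g$ are multipliers. By Lemma~\ref{lem:represent}, a minimizer $\Gamma=\sum_kp_k|\Psi_k\rangle\langle\Psi_k|$ in \eqref{eq:F} is an equilibrium state of both operators. So each $\Psi_k$ is an eigenvector of both, and the two eigenvalues differ by a constant $c$ that does not depend on $k$.

Let $u=\nu-\nu'$. Test both eigenvalue equations with $\zeta\Psi_k\in\cC_N$, where $\zeta\in C_c^\infty(\R^{dN})$ is symmetric, and subtract. The function $(\sum_iu(x_i)-c)|\Psi_k|^2$ is symmetric and integrable, so we obtain
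\begin{equation}\label{eq:HK}
\Bigl(\sum_{i=1}^Nu(x_i)-c\Bigr)\Psi_k=0\qquad\text{almost everywhere, for all }k.
\end{equation}

If $\theta>0$, the $\Psi_k$ form a basis of $\bigwedge^NL^2(\Omega;\C^q)$. Hence $\sum_iu(x_i)=c$ almost everywhere on $\Omega^N$, and $u$ is constant.

If $\theta=0$, fix $t\in\R$ and let $A=\{x\in\Omega:u(x)>t\}$. Let $P$ be multiplication by the indicator of $\{Y:c-\sum_{i\ge2}u(x_i)>t\}$. By \eqref{eq:HK}, $1_A(x)U(x)=PU(x)$. Since $P$ does not depend on $x$, we have $1_A\phi=|PU|\in H^1$. Irreducibility gives $\int_A\rho\in\{0,N\}$ for every $t$, so $u$ is constant.
\end{proof}

\section{Differentiability of the exchange-correlation functional}\label{sec:xc}

\begin{proof}[Proof of Theorem~\ref{thm:xc}]
Let $\Delta\phi/\phi+\nu_w$ and $\Delta\phi/\phi+\nu_0$ represent $\rho$ for $(w,\theta)$ and $(0,\theta)$, respectively. For each of the two interactions, every multiplier comes from a representing potential, by Proposition~\ref{prop:main} and Lemma~\ref{lem:represent}. By Theorem~\ref{thm:HK}, its multipliers therefore agree on $\cA_0$. So \eqref{eq:derivative} applies to $F_w$ and to $F_0$. The term $B$ cancels in the difference, and the Hartree term is a quadratic polynomial in $t$. The claimed formula follows with
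\begin{equation}\label{eq:vxc}
v_\xc=\nu_0-\nu_w-v_H\in L^1(\rho).
\end{equation}
Uniqueness up to a constant holds because $\cA$ contains $C_c^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Take for $\nu_w$ the function from Proposition~\ref{prop:ordinary}. By \eqref{eq:ordinary} and \eqref{eq:vxc},
\[
\int|\nabla f|^2+(v+v_H+v_\xc)|f|^2=\fh_{\nu_w}(f)+\int(\nu_0-\nu_w)|f|^2=\fh_{\nu_0}(f)\qquad\text{for }f\in\cC .
\]
The first assertion now follows from Lemma~\ref{lem:closable} and the choice of $\nu_0$.

For $\theta=0$, the ground-state energy of $\sum_ih_i$ is the sum of the $N$ lowest min-max values of $h$, counted with spin. This is also the infimum of $\Tr h\gamma$ over $0\le\gamma\le1$ with $\Tr\gamma=N$. By the bathtub principle, every minimizer satisfies \eqref{eq:aufbau}.

It remains to treat molecules. Their eigenfunctions are real analytic outside the collision set, which is a closed null set with connected complement. So every ground state is nonzero almost everywhere, and $\rho>0$ almost everywhere. Suppose that $g=1_A\in\cA$, where $A$ and its complement have positive measure. From $g^2=g$ we get $\nabla g=0$. Let $\Psi\in\cC_N$ be an eigenvector of the equilibrium state and $\chi=\prod_ig(x_i)$. By Lemma~\ref{lem:calculus}, $\chi\Psi\in\cQ_N$ and $\nabla(\chi\Psi)=\chi\nabla\Psi$. The energy of $\Psi$ is thus the sum of the energies of $\chi\Psi$ and $(1-\chi)\Psi$. Both are nonzero, so both are ground states. But each vanishes on a set of positive measure, which is impossible.
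\end{proof}

\section{Local regularity of the Kohn-Sham potential}\label{sec:reg}

\subsection{Positive temperature}
We use three local facts about the operator $-\operatorname{div}(a\nabla\cdot)$ in $\R^3$, where $a$ is locally bounded above and away from zero. Let $p>3$.
\begin{enumerate}[label=(E\arabic*)]
\item A nonnegative weak supersolution of $-\operatorname{div}(a\nabla y)+by=0$ with $b\in L^p_\loc$ is either zero or locally bounded away from zero \cite{Tru73}.
\item Weak solutions of $-\operatorname{div}(a\nabla y)=b$ satisfy interior $C^\alpha$ estimates in terms of $\norm y_{L^2}+\norm b_{L^p}$ \cite[Theorem 8.24]{GT01}.
\item If $a$ is H\"older continuous, the same norms control $\nabla y$ in $L^\infty$ in the interior \cite[Section 8.11]{GT01}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
\emph{Step 1: the density.} Let $H=H_N(v,w)$. The growth of $v$ gives $\Tr e^{-tH}<\infty$ for all $t>0$. So the Gibbs state satisfies $\sum_kp_k\norm{H\Psi_k}^2<\infty$, and $\int|x|^\epsilon\rho<\infty$. The potential in $H$ is the sum of a nonnegative $L^2_\loc$ function and an infinitesimally $\Delta$-bounded one. Hence $H$ is essentially self-adjoint on $C_c^\infty\cap\cH_N$ \cite[Theorem X.29]{RS75}.

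View $\Phi\in C_c^\infty\cap\cH_N$ as a function of $x=x_1$ with values in $\cK=\C^q\otimes\cH_{N-1}$. Choose $c$ such that $A=H_{N-1}(v,w)+c\ge0$. For $\chi\in C_c^\infty(\R^3)$,
\[
(-\Delta_x+A)(\chi\Phi)=\chi(H+c)\Phi-[\Delta_x,\chi]\Phi-\sum_{j\ge2}w(x,x_j)\chi\Phi-v\chi\Phi .
\]
The norm of the left side is at least $\norm{\Delta_x(\chi\Phi)}$, since $-\Delta_x$ and $A$ commute and are nonnegative. Because $w^2\in\cW$, the first three terms on the right are bounded by $C(\norm{H\Phi}+\norm\Phi_{H^1})\le C'(\norm{H\Phi}+\norm\Phi)$. For the last term, the Sobolev inequality gives
\[
\norm{v\chi\Phi}\le\norm v_{L^2(\operatorname{supp}\chi)}\norm{\chi\Phi}_{L^\infty(\R^3;\cK)}\le\tfrac12\norm{\Delta_x(\chi\Phi)}+C\norm\Phi .
\]
By density, we conclude that
\begin{equation}\label{eq:H2}
\norm{\chi\Phi}_{H^2(\R^3;\cK)}\le C_\chi(\norm{H\Phi}+\norm\Phi)\qquad\text{for all }\Phi\in\operatorname{dom}H .
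\end{equation}
Therefore the function $U$ in \eqref{eq:U} and the density $\rho=|U|^2$ lie in $H^2_\loc$. In particular, they are locally H\"older continuous.

By \eqref{eq:H2}, the map $\Phi\mapsto\Phi(x_0,\cdot)$ is continuous in the graph norm for each $x_0$. If $\rho(x_0)=0$, this map vanishes on all $\Psi_k$, and hence on all of $\operatorname{dom}H$. This is false, since $\operatorname{dom}H\supset C_c^\infty\cap\cH_N$. So $\rho>0$ everywhere and $\phi\in H^2_\loc$. It follows from \eqref{eq:ordinary} that $\nu_w=v-\Delta\phi/\phi\in L^2_\loc$. By \eqref{eq:vxc}, it remains to study $\nu_0$.

\emph{Step 2: a formula for $\nu_0$.} Since $\sum_ih_i$ has a Gibbs state, $\Tr e^{-h/\theta}<\infty$. Let $\psi_j$ be a real eigenbasis of $h$ in $L^2(\R^3)$, with eigenvalues $e_1\le e_2\le\cdots$. Then $\rho=\sum_jn_j\psi_j^2$. The spin-summed occupation number $n_j$ depends only on $e_j$, and $0<n_j\le Ce^{-e_j/\theta}$. The kinetic energy $\sum_jn_j\norm{\nabla\psi_j}^2$ is finite, so $\psi_j\in\cC$. As $\fh_{\nu_0}(|\psi_1|)=\fh_{\nu_0}(\psi_1)$, we may choose the basis with $\psi_1\ge0$.

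The sum $\sum_jn_j\inner{\psi_j,(-\Delta+|x|^\epsilon)\psi_j}$ is finite, and the eigenvalues of $-\Delta+|x|^\epsilon$ grow at least like $j^\delta$ for some $\delta>0$. So the $j$-th largest occupation number is $O(j^{-1-\delta})$. Since $|e_j|\le C+\theta|\log n_j|$, we obtain $\sum_jn_j|e_j|^p<\infty$ for all $p$.

Put $u_j=\sqrt{n_j}\,\psi_j/\phi$. Then $u=(u_j)\in H^1_\loc(\R^3;\ell^2)$ and $|u|=1$. By Jensen's inequality,
\begin{equation}\label{eq:moments}
\sum_je_j^2u_j^2\in L^p_\loc\qquad\text{for all }p<\infty .
\end{equation}
The eigenvalue equations read
\begin{equation}\label{eq:uj}
-\operatorname{div}(\rho\nabla u_j)+(\nu_0-e_j)\rho u_j=0,
\end{equation}
and they may be tested with bounded $H^1$ functions of compact support. Test with $\chi u_j$, sum over $j$, and use $\sum_ju_j\nabla u_j=0$. This gives
\begin{equation}\label{eq:nu0}
\nu_0=\sigma-|\nabla u|^2,\qquad\text{where }\sigma=\sum_je_ju_j^2\in L^p_\loc\text{ for all }p<\infty .
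\end{equation}

\emph{Step 3: a bound on $\nabla u$.} By \eqref{eq:uj} and \eqref{eq:nu0}, $u_1$ is a supersolution for $-\operatorname{div}(\rho\nabla\cdot)+(\sigma-e_1)\rho$. By (E1), it is locally bounded away from zero. Thus $u$ stays locally inside a hemisphere, as in the regularity theory for harmonic maps of \cite{HKW77}. The function $y=u/u_1$ belongs to $H^1_\loc\cap L^\infty_\loc$. Test the $j$-th equation with $\chi u_1$ and the first with $\chi u_j$. Subtraction eliminates $\nu_0$ and leaves the linear equations
\[
-\operatorname{div}(a\nabla y_j)=(e_j-e_1)\,a\,y_j,\qquad a=\rho u_1^2=\rho/|y|^2 .
\]
By \eqref{eq:moments}, the right side belongs to $L^p_\loc(\R^3;\ell^2)$ for all $p$. Applying (E2) to $\inner{c,y}$, uniformly over unit vectors $c\in\ell^2$, shows that $y$ is locally H\"older continuous. Then so is $a$, and (E3) shows in the same way that $\nabla y$ is locally bounded. Since $u=y/|y|$ and $|y|\ge1$, also $\nabla u$ is locally bounded. By \eqref{eq:nu0}, $\nu_0\in L^p_\loc$ for all $p<\infty$, and therefore $v_\xc\in L^2_\loc$.

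Finally, $C_c^\infty\subset\cC$ because $\rho$ is continuous and positive. Any $f\in\cC$ is approximated in the form norm by compactly supported cutoffs, by dominated convergence, and these are approximated by their mollifications. So $C_c^\infty$ is a form core, and $h$ is the Friedrichs extension.
\end{proof}

\subsection{Zero temperature}
A three-particle function that changes sign under all reflections vanishes whenever the particles lie in a plane through the origin. This is familiar from excited atomic states of unnatural parity. We choose the potentials so that such a function becomes the ground state.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\emph{Step 1: the potentials.} Choose smooth nonnegative radial functions $V_1,V_2,\zeta$ on $\R^3$ as follows.
\begin{itemize}
\item $V_1=(|x|-1)^2$ near $|x|=1$, $V_1>0$ elsewhere, and $V_1=1$ for $|x|\ge3$.
\item $V_2\in C_c^\infty$, $V_2=(|x|-\sqrt2)^2$ near $|x|=\sqrt2$, and $V_2>0$ on the rest of $\{|x|\le2\}$.
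\item $\zeta\in C_c^\infty(\R^3\setminus\{0\})$, $\zeta\le1$, and $\zeta=1$ near $|x|=\sqrt2$.
\end{itemize}
For large $R$, let
\[
v(x)=\frac{V_1(x/R)-1}R,\qquad\eta(x)=\frac{V_2(x/R)}R-\frac{\zeta(x/R)}{|x|}.
\]
Both are $O(1/R)$ in every $C^k$, and $w\ge0$. After the dilation $x_i=Ry_i$, the operator $R^2H_3(v,w)+3R$ becomes $P=-\Delta+R\,\mathcal U$, where
\[
\mathcal U=\sum_iV_1(y_i)+\sum_{i<j}\Bigl(V_2(y_i-y_j)+\frac{1-\zeta(y_i-y_j)}{|y_i-y_j|}\Bigr).
\]
We first consider $P$ on all of $L^2(\R^9)$. It commutes with permutations and with the diagonal action of $O(3)$. Its essential spectrum lies in $[R,\infty)$.

Write $y=(y_1,y_2,y_3)$, and let $\xi\in\R^6$ collect the numbers $|y_i|-1$ and $|y_i-y_j|-\sqrt2$. Then $\{\xi=0\}$ is the set of orthonormal frames. We have $\mathcal U=|\xi|^2$ for small $|\xi|$, and $\mathcal U\ge c_\delta>0$ on $\{|\xi|\ge\delta\}$ for each $\delta>0$.

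\emph{Step 2: the invariant sector.} We apply the harmonic approximation, as in \cite{Sim83}. For small $\delta$, the map $y\mapsto\xi$ is a submersion on $\{|\xi|<\delta\}$, and its fibres are the $O(3)$-orbits. For invariant functions $f$ supported there, the form of $P$ and the squared norm are
\[
\int\Bigl(\sum_{a,b}g^{ab}\,\partial_a\bar f\,\partial_bf+R|\xi|^2|f|^2\Bigr)j\,d\xi\qquad\text{and}\qquad\int|f|^2j\,d\xi,
\]
with smooth positive $(g^{ab})$ and $j$. Up to a factor $1+O(\delta)$, these are the expressions for a harmonic oscillator, whose first two eigenvalues are $\sqrt R\,\epsilon_0<\sqrt R\,\epsilon_1$. An IMS localization with cutoffs depending on $|\xi|$ costs $O(\delta^{-2})$, and the outer piece has energy at least $c_{\delta/2}R$. Let $R\to\infty$ and then $\delta\to0$. The first two min-max values of $P$ on $O(3)$-invariant functions are thus
\begin{equation}\label{eq:gap}
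\sqrt R\,(\epsilon_0+o(1))\qquad\text{and}\qquad\sqrt R\,(\epsilon_1+o(1)).
\end{equation}
In particular, $P$ has a ground state $\Phi_0>0$ with energy $E_0=O(\sqrt R)$. It is simple, and hence invariant under $O(3)$ and permutations. Moreover, for fixed $\delta$, every normalized $\Phi$ with energy at most $E_0+1$ satisfies
\begin{equation}\label{eq:conc}
\int_{|\xi|\ge\delta}|\Phi|^2=O(R^{-1/2}).
\end{equation}

\emph{Step 3: the fermionic ground states.} Let $f=\chi(|\xi|)\operatorname{sgn}\det(y_1,y_2,y_3)$, where $\chi$ is smooth, has small support, and equals $1$ near $0$. Then $f$ is smooth and antisymmetric. By \eqref{eq:conc}, the Rayleigh quotient of $f\Phi_0$ is
\[
E_0+\frac{\int|\nabla f|^2\Phi_0^2}{\int f^2\Phi_0^2}=E_0+O(R^{-1/2}).
\]
Taking all spins up, we see that the fermionic ground-state energy satisfies $E_1\le E_0+O(R^{-1/2})$. It is therefore an eigenvalue of finite multiplicity.

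Let $\Phi$ be a spin component of a fermionic ground state, so that $P\Phi=E_1\Phi$. Two of the three spins agree. Hence $\Phi$ is antisymmetric in two variables and orthogonal to $\Phi_0$. Decompose
\[
\Phi=\Phi_++\Phi_-+\Phi_\perp,
\]
where $\Phi_\pm$ are $SO(3)$-invariant with parity $\pm1$, and $\Phi_\perp$ has mean zero on each $SO(3)$-orbit. Each part solves the same eigenvalue equation and is orthogonal to $\Phi_0$. By \eqref{eq:gap}, $\Phi_+=0$ for large $R$.

The quotient $\Phi_\perp/\Phi_0$ also has mean zero on each orbit. We use in turn the ground-state representation, the Poincar\'e inequality on $SO(3)$, and \eqref{eq:conc} together with $|y|=\sqrt3$ on $\{\xi=0\}$. This gives
\[
(E_1-E_0)\norm{\Phi_\perp}^2\ge\int\Phi_0^2\Bigl|\nabla\frac{\Phi_\perp}{\Phi_0}\Bigr|^2\ge c\int_{|y|<2}|\Phi_\perp|^2\ge\frac c2\norm{\Phi_\perp}^2,
\]
with $c>0$ independent of $R$. So $\Phi_\perp=0$ for large $R$.

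Thus $\Phi=\Phi_-$ changes sign under every reflection. It is continuous, and each configuration $(0,y_2,y_3)$ is fixed by a reflection. Hence $\Phi(0,\cdot)=0$. Since $\Phi\in H^2(\R^9)\subset C^{1/2}(\R^3;L^2(\R^6))$, every pure or ensemble ground-state density satisfies
\begin{equation}\label{eq:vanish}
\rho(x)\le C|x| .
\end{equation}
This proves (i).

\emph{Step 4: exclusion of $L^{3/2}_\loc$ potentials.} Suppose that $h=-\Delta+v_s$ as in (ii) reproduces $\rho$. The one-body density matrix of the ensemble satisfies \eqref{eq:aufbau}. So $e=\inf\operatorname{spec}h$ is an eigenvalue, with a real eigenfunction $\psi$ such that $\psi^2\le C\rho$. The potential $v_s$ is infinitesimally form bounded on bounded sets, so the form domain lies in $H^1_\loc$ by IMS localization. Taking absolute values does not increase the form. Hence $f=|\psi|$ is a nonzero weak solution of $\Delta f=Vf$, where $V=v_s-e$.

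For $\delta>0$, the function $\ell_\delta=\log(f+\delta)$ satisfies $\Delta\ell_\delta+|\nabla\ell_\delta|^2\le|V|$. Testing with the square of a cutoff bounds $\nabla\ell_\delta$ in $L^2_\loc$, uniformly in $\delta$. Since $f\ne0$, the Poincar\'e inequality shows that $\ell=\log f\in H^1_\loc$, and $\Delta\ell\le|V|$. The spherical mean $\bar\ell(r)$ therefore satisfies, for almost every $r$,
\[
4\pi r^2\bar\ell'(r)\le\int_{B_r}|V|\le Cr\norm V_{L^{3/2}(B_r)}=o(r)\qquad\text{as }r\to0 .
\]
Integration gives $\bar\ell(r)\ge-o(\log(1/r))$. But \eqref{eq:vanish} gives $\bar\ell(r)\le-\frac12\log(1/r)+C$. This contradiction proves (ii).
\end{proof}

\begin{remark}[The role of the temperature]
The proof also works if $V_1\ge1$ for $|x|\ge3$ and $V_1=|x|^2$ for large $|x|$. The resulting system satisfies the hypotheses of Theorem~\ref{thm:regular}. It has a Kohn-Sham potential in $L^2_\loc$ for every $\theta>0$, and none in $L^{3/2}_\loc$ for $\theta=0$.
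\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

Once the Bohm potential is admitted, the only restrictions on an equilibrium density are finite kinetic energy and, at positive temperature, finite entropy. The Bohm potential is the same for all interactions. It therefore cancels from the exchange-correlation potential, which is an ordinary function. Several questions remain.
\begin{enumerate}[label=(\arabic*)]
\item (Positivity for molecules) Theorem~\ref{thm:counter} does not decide whether ground-state densities are strictly positive for the exact Coulomb interaction \cite{FHHS}. It shows that no argument covering all smooth external potentials can be stable under small smooth changes of the interaction.
\item (Pure states) By Lemma~\ref{lem:represent}, $\rho$ is a pure ground-state density exactly when \eqref{eq:F} has a pure minimizer. This can fail in three dimensions \cite{Lie83}, and we have no explicit criterion in terms of $\rho$.
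\item (Grand canonical ensemble) We have kept the particle number fixed. The estimates in Proposition~\ref{prop:main} depend on $N$, so the interacting problem on Fock space needs a further argument.
\item (Behaviour at infinity) Integrability against $\rho$ says little about the tails of $v_\xc$. In view of \cite{OAI26}, it would be useful to know for which systems $v_\xc$ is bounded.
\end{enumerate}

\end{document}
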